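\documentclass[12pt,reqno]{article}
\usepackage{fullpage,mathtools,amsthm,amssymb,mathrsfs,hyperref}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ffi}{\varphi}
\newcommand{\half}{\tfrac12}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Wb}{\overline{\mathcal{W}}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\Ll}{\mathscr{L}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\tg}{\tilde\gamma}
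\newcommand{\tBox}{\widetilde\Box}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
\title{Future complete high-frequency solutions to the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct asymptotically flat, future geodesically complete vacuum spacetimes which converge, uniformly up to null infinity, to a given solution of the Einstein--massless Vlasov system. The limit need not be small or symmetric. We assume that it has a smooth null infinity and that its matter is a superposition of null dusts escaping without caustics. This gives a global in time version of the reverse Burnett conjecture, and solves, towards the future, a problem of Huneau and Luk. We replace the dusts by gravitational waves one at a time. Each step relies on a high-frequency ansatz which is regular at null infinity, and on energy estimates backwards in time which are uniform in the wavelength.
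\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Presentation of the result}

This article concerns the long time behaviour of \emph{high-frequency solutions} to the Einstein vacuum equations
\begin{equation}\label{EVE}
\Ric(g)=0
\end{equation}
on $\R_+\times\R^3$. A gravitational wave of amplitude and wavelength $\lambda$ carries an energy of order one. When $\lambda\to0$ the wave disappears but its energy remains, and the limiting metric is expected to solve the Einstein equations with massless collisionless matter. This effect is called \emph{backreaction}.

In \cite{T21}, Touati proved global existence of high-frequency solutions to a semi-linear wave equation with a null structure. That equation has no backreaction, and the result was proposed as a first step towards \eqref{EVE}. Huneau and Luk \cite[Problem 8.5]{HLs} then asked for geodesically complete high-frequency vacuum spacetimes near Minkowski spacetime whose limit solves the Einstein--massless Vlasov system. They noted that the known global constructions require $\mathbb T^2$ symmetry. Here is an informal statement of our answer; the precise one is Theorem \ref{main}.

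\begin{thm}\label{rough}
Let $g$ be a future complete, asymptotically flat solution of the Einstein--massless Vlasov system on $\R_+\times\R^3$ with a smooth null infinity. Assume that its matter is a finite or continuous superposition of pairwise transverse null dusts, which go from a compact set to null infinity without caustics. Then there are smooth, asymptotically flat, future complete solutions $g_n$ of \eqref{EVE} such that
\begin{itemize}
\item $g_n\to g$ uniformly on $\R_+\times\R^3$, with the decay rate of a wave,
\item $\dr(g_n-g)$ is bounded in $L^p(\R^3)$ for all $2\le p<\infty$, uniformly in time, and in $L^\infty$ if there are finitely many dusts.
\end{itemize}
\end{thm}

We comment on the scope of this theorem.
\begin{itemize}
\item There is no smallness assumption. For instance, Vaidya spacetimes of any mass are limits of future complete vacuum spacetimes. Near Minkowski spacetime the assumption on the matter holds for every smooth compactly supported Vlasov field, and we construct such limits with prescribed matter at null infinity (Proposition \ref{examples}).
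\item If $g$ is not vacuum, then $g_n$ is unbounded in $H^s_{\mathrm{loc}}$ for every $s>1$, since \eqref{EVE} would otherwise pass to the limit. Completeness therefore does not follow from the stability theorems \cite{CK,LR}, even if $g$ is small.
\item The result concerns the future only. Completeness in both time directions would require following the waves through caustics, which we do not do. Moreover the data of $g_n$ are produced by the construction, and we make no claim about arbitrary oscillating data.
\end{itemize}

\subsection{Strategy of proof}

\subsubsection{Solving from null infinity}

We keep $g_n=g$ in a region $\V$ near timelike infinity which the matter does not enter, and we solve the equations towards the past. Outside $\V$, a conformal rescaling gives $g$ bounded geometry, with a time function $\tau\approx\log r$; this is the edge-b structure used by Hintz and Vasy \cite{HV}. Energy estimates then lose only a factor $e^{C\tau}$. This loss is harmless if the error of the ansatz vanishes to infinite order at null infinity, which we arrange by a Bondi--Sachs expansion \cite{BBM,Sa}. We need neither a null condition nor a separate treatment of the constraint equations. Constructions from infinity appear in \cite{DHR,LS}.

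\subsubsection{One dust at a time}

As in \cite{HL25}, we first approximate the Vlasov field by finitely many dusts. A multiphase ansatz is hard to control at large distances, where all the phases become nearly parallel. So we convert a single dust into a wave, and obtain an \emph{exact} solution with one dust fewer. We then repeat this with a much shorter wavelength, in the manner of Nash \cite{Na}. Each step has one phase and no resonance. The price is that the remaining dusts must be propagated on an oscillating metric.

\subsubsection{The remainder}

Let $L$ be the gradient of the phase. The equation for the remainder $h$ contains a term of size $\lambda^{-1}h(L,L)$, which expresses that $h$ moves the wave fronts. We absorb it in an unknown shift of the phase, regularised at scale $\lambda$. This combines the modulated phase of Grenier \cite{Gr} with the frequency cut-off of Touati \cite{T22}. The dusts also appear to lose a derivative. We recover it from the Raychaudhuri equation and an elliptic estimate on the wave fronts, a mechanism familiar from \cite{CK}.

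\subsection{Burnett's conjecture}

Approximate high-frequency solutions of \eqref{EVE} go back to Choquet-Bruhat \cite{CB}. Burnett \cite{Bu} conjectured that high-frequency limits of vacuum spacetimes solve the Einstein--massless Vlasov system, and asked whether every solution arises in this way. We refer to \cite{HLs} for the first question. For the second, Huneau and Luk treated small $\mathbb U(1)$-symmetric solutions, first for dusts \cite{HL18} and then for Vlasov fields \cite{HL25}. Without symmetry, Luk and Rodnianski \cite{LuR} treated two dusts, and Touati \cite{T22,T24} any finite number of small dusts. All these results are local in time. Angelopoulos \cite{An} propagated rough vacuum solutions up to a piece of null infinity. On the side of the limit, the stability of Minkowski spacetime for the Einstein--massless Vlasov system is proved in \cite{Ta,BFJST}, and by conformal methods in \cite{JTV}.

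\section{Preliminaries}

\subsection{Notations and function spaces}

\subsubsection{Coordinates}

Let $\M=\R_+\times\R^3$, with coordinates $(t,z)$, Cartesian derivatives $\dr$ and Minkowski metric $\eta$. We set
\[
\omega=\frac z{|z|},\quad r=3+\sqrt{1+|z|^2},\quad u=t-r,\qquad \W=\{u\le-1\},\quad \V=\{u\ge-1\}.
\]
The whole construction takes place in $\W$, where we define
\[
\Lambda=r|u|,\qquad x=|u|/r\in(0,1],\qquad \tau=-\log x,\qquad \sigma=\log|u|.
\]
The level sets of $\tau$ are denoted by $\Sigma_\tau$, so that $\Sigma_0=\{t=0\}$. For $r\ge5$ we use the coordinates $(\sigma,x,y^A)$, where $y^A$ are coordinates for $\omega$. Adding the part $\I=\{x=0\}$ of null infinity to $\W$ gives a manifold $\Wb$.

We fix a Riemannian metric $e$ on $\W$ equal to $\d\sigma^2+\d\tau^2+x^{-1}\d\omega^2$ for $r\ge5$. It has bounded geometry. We denote its connection by $D$, and norms refer to $e$ unless stated otherwise. One computes
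\begin{equation}\label{model}
\Lambda^{-1}\eta=2\,\d\sigma(\d\sigma+\d\tau)+x^{-1}\d\omega^2-x\,\d\sigma^2+O(r^{-1}).
\end{equation}
To a metric $g$ we associate $\gamma=\Lambda^{-1}g$ and $\hat g=r^{-2}g=x\gamma$. Hatted operators refer to $\hat g$. We write $\bar k=k-\half(\tr_gk)g$, and $\odot$ for the symmetrised product.

\subsubsection{Function spaces}

Fix $\kappa\in(\half,1)$. For $w\in\half\mathbb N$, let $\Sc^w$ be the Fr\'echet space of smooth covariant tensors on $\W$ with the following property: in the coframe $(\d\sigma,\d\tau,\d y^A)$, each component with $j$ angular indices is $x^{\lceil w-j/2\rceil}|u|^{-\kappa}$ times a function which is bounded with all its derivatives in $(\sigma,x,y)$. Thus $|k|\lesssim x^w|u|^{-\kappa}$, and only integer powers of $x$ occur. We call $w$ the \emph{weight}, and the class of $k$ modulo $\Sc^{w+1/2}$ its \emph{leading part}. Weights are preserved by $D$ and add under products. A tensor is \emph{flat} if it lies in $\Sc^\infty=\bigcap_w\Sc^w$. The subspace $\Sc^w_0$ consists of the tensors which extend smoothly by zero to $\V$.

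For Cartesian components we use the norm
\[
[k]=\sup_\W\ r|u|^\kappa\sum_{\alpha,\beta}\left(|u|^{-1}|k_{\alpha\beta}|+|\dr k_{\alpha\beta}|\right).
\]
The vector fields $|u|\dr_\alpha$ are bounded with all their $D$-derivatives, and a scalar of weight $\frac32$ has weight $2$. Hence
\begin{equation}\label{cart}
[\Lambda k]\lesssim\sup x^{-2}|u|^\kappa(|k|+|Dk|),\qquad\text{and}\qquad k\mapsto[\Lambda k]\text{ is continuous on }\Sc^{3/2}.
\end{equation}

\subsubsection{Admissible solutions}

\begin{mydef}
A smooth time-oriented Lorentzian metric $g$ on $\M$ is \emph{admissible} if $\Sigma_0$ is a Cauchy hypersurface, $\Lambda^{-1}(g-\eta)\in\Sc^1$, $\d\tau$ is timelike on $\W$, and $\d u$ is timelike on $\{u=-1\}$, both functions increasing towards the future there.
\end{mydef}

Then $\hat g$ is smooth on $\Wb$. For bounded $u$, the condition on $g-\eta$ is the usual normal form of a smooth null infinity \cite[\S11.1]{Wa}. On $\Sigma_0$ it gives $\dr^k(g-\eta)=O(r^{-\kappa-k})$. By \eqref{model}, $\gamma$ and $\gamma^{-1}$ are bounded with all their $D$-derivatives, and $\d\tau$ is uniformly timelike for $\gamma$.

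\begin{mydef}\label{dust}
Let $A$ be a compact metric space. A \emph{family of dusts} on $g$ consists of an open set $\Oc\subset A\times(\Wb\setminus\{\sigma=0\})$ and of functions $u_a$ and $\hat\rho_a=r^2\rho_a\ge0$ on its fibres $\Oc_a$, smooth up to $\I$ and with all derivatives continuous on $\Oc$, such that:
\begin{enumerate}
\item with $\hat L_a=\hat\nabla u_a$, we have
\begin{equation}\label{matter}
\hat g^{-1}(\d u_a,\d u_a)=0,\qquad \dive_{\hat g}(\hat\rho_a\hat L_a)=0;
\end{equation}
\item $\hat L_ax\ne0$, each integral curve of $\hat L_a$ (or \emph{ray}) joins $\Sigma_0$ to $\I$ within $\Oc_a$, and $\hat\rho$ has compact support in $\Oc$;
\item $\d u_a\wedge\d u_b\neq0$ on $\Oc_a\cap\Oc_b$ if $a\ne b$.
\end{enumerate}
An \emph{admissible solution} consists of an admissible metric, a family of dusts and a finite positive Borel measure $\mu$ on $A$ such that
\begin{equation}\label{EV}
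\Ric(g)=T:=\int_A\rho_a\,\d u_a\otimes\d u_a\,\d\mu(a)\qquad\text{on }\M.
\end{equation}
\end{mydef}

The equations \eqref{matter} are equivalent to the same equations for $(g,u_a,\rho_a)$. So $T$ is trace-free and conserved, and \eqref{matter}--\eqref{EV} is the Einstein--massless Vlasov system for particles moving along the rays. Since the rays are transverse to $\I$, the dusts are determined by the values of $u_a$ and $\hat\rho_a$ on $\I$. If $g'$ is a small, or formal, perturbation of $g$ in $\Lambda\Sc^{3/2}$, we denote by $T[g']$ the tensor obtained by solving \eqref{matter} on $g'$ with the same values on $\I$. Note that $\hat g'=\hat g$ on $\I$.

\subsection{Useful estimates}

Given $\lambda\in(0,1]$, $M\ge3$ and $\tau_1\ge0$, we set
\[
\|v\|_N=\sup_{\tau\ge\tau_1}\ \sup_{\sigma_0\ge0}\ e^{M\tau}\sum_{k\le N}\lambda^k\left\|\frac{|u|^\kappa}{\cosh(\sigma-\sigma_0)}D^kv\right\|_{L^2(\Sigma_\tau)}.
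\]
We integrate over the part of $\Sigma_\tau$ where $v$ is defined. We write $\|v\|_{N,\zeta}$ when the weight is multiplied by a function $\zeta\ge0$. The spatial weight has bounded logarithmic derivatives, uniformly in $\sigma_0$. The constants in the next three lemmas do not depend on $M$, $\tau_1$ or $\lambda$.

\begin{lem}\label{energy}
Let $\tg$ be a Lorentzian metric with $\tg,\tg^{-1},D\tg$ bounded and $\d\tau$ uniformly timelike, and let $\tBox=\tg^{\alpha\beta}D_\alpha D_\beta$. If $v\in\Sc_0^\infty$ and $M$ is large, then
\[
\|v\|_0+\|Dv\|_0\lesssim M^{-1}\|\tBox v\|_0 .
\]
Let $L$ be a vector field with $L$, $DL$ and $1/L\tau$ bounded, on a domain which its integral curves do not leave as $\tau$ increases. If $v$ is flat, $M$ is large and $\zeta$ does not decrease along these curves, then $\|v\|_{0,\zeta}\lesssim M^{-1}\|D_Lv\|_{0,\zeta}$.
\end{lem}

\begin{proof}
We use the usual energy identities towards the past. The boundary term and the term containing $L\zeta$ have the good sign. Gronwall's lemma bounds the norm at time $\tau$ by the integral over $\tau'\ge\tau$ of $e^{C(\tau'-\tau)}$ times the norm of the source. It remains to integrate $e^{(C-M)(\tau'-\tau)}$.
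\end{proof}

\begin{lem}\label{elliptic}
Let $S$ be an integrable plane field tangent to the $\Sigma_\tau$, with a metric comparable to $e$. Assume that $S$, its metric and $\zeta$ are bounded with their first derivatives, and that $\zeta$ vanishes near the boundary of the domain. Then
\[
\|D^2v|_S\|_{0,\zeta}\lesssim\|\tr_SD^2v\|_{0,\zeta}+\|Dv\|_0 .
\]
\end{lem}

\begin{proof}
By a partition of unity we may assume that $S$ has an orthonormal frame $X_1,X_2$ with bounded derivatives. With $v_i=X_iv$ we have
\begin{align*}
\sum_{i,j}|X_iv_j|^2&=(X_1v_1+X_2v_2)^2+([X_1,X_2]v)^2\\
&\quad-2X_1(v_1X_2v_2)+2X_2(v_1X_1v_2)+2v_1[X_1,X_2]v_2 .
\end{align*}
We integrate against the squared weight. Since $[X_1,X_2]$ is a bounded combination of $X_1$ and $X_2$, the second line contributes terms bounded by $\zeta|X_iv_j||Dv|$, which we absorb.
\end{proof}

\begin{lem}\label{moll}
There are smoothing operators $\Pi_\delta$, $0<\delta\le1$, which preserve vanishing on $\V$, such that $\Pi_\delta v$ at time $\tau$ only depends on $v$ at times $\ge\tau+c\delta$ for some fixed $c>0$, and
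\begin{gather*}
\|\Pi_\delta v\|_N+\delta\|D\Pi_\delta v\|_N+\delta\|\Pi_\delta Dv\|_N\lesssim\|v\|_N,\\
\delta^{-1}\|v-\Pi_\delta v\|_N+\|[P,\Pi_\delta]v\|_N\lesssim\|v\|_N+\|Dv\|_N
\end{gather*}
for any second order operator $P$ whose coefficients are bounded with all their derivatives.
\end{lem}

\begin{proof}
Take a uniform partition of unity in charts having $\tau$ as a coordinate. In each chart, convolve at scale $\delta$ with a kernel supported near a short future timelike vector. The estimates are the standard ones for mollifiers, the last being Friedrichs' lemma.
\end{proof}

\section{Main result}

Below, \emph{complete} means future causally geodesically complete.

\begin{thm}\label{main}
Let $(g,u_a,\rho_a,\mu)$ be a complete admissible solution for which $\d t$ is timelike. There are complete admissible metrics $g_n$ on $\M$ such that $\Ric(g_n)=0$, $g_n=g$ on $\V$, and, in Cartesian components,
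\begin{gather}
\sup_\W\ r|u|^{\kappa-1}|(g_n-g)_{\alpha\beta}|\longrightarrow0,\label{C0}\\
\sup_n\ \sup_{t\ge0}\ \big\|r^{1-\frac2p}\,\dr(g_n-g)_{\alpha\beta}(t)\big\|_{L^p(\R^3)}<\infty\qquad\text{for }2\le p<\infty.\label{Lp}
\end{gather}
If $\mu$ has finite support, \eqref{Lp} also holds for $p=\infty$.
\end{thm}

In particular $\dr g_n\rightharpoonup\dr g$ weakly in $L^p_{\mathrm{loc}}$. The main step is the following theorem. For $J=0$ it produces vacuum metrics, and is the analogue for \eqref{EVE} of the solutions of \cite{T21}.

\begin{thm}\label{step}
Consider an admissible solution with $A=\{0,\dots,J\}$ and $\mu$ the counting measure, such that each $\hat\rho_j|_\I$ is the square of a smooth function. Let $\lambda=\lambda_n\to0$. For $n$ large there is an admissible solution of the same kind with dusts labelled by $\{1,\dots,J\}$ only, whose metric $g_\lambda$ equals $g$ on $\V$ and satisfies
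\begin{equation}\label{shape}
\Big[g_\lambda-g-\lambda W\Big(\cdot,\frac{\Phi_\lambda}\lambda\Big)\Big]\lesssim\lambda,\qquad W(\cdot,\theta)=F_1\cos\theta+F_2\cos2\theta .
\end{equation}
Here $\Phi_\lambda=u_0+O(\lambda)$ in $C^\infty$, $[F_l]<\infty$ and $|F_1|_g^2+4|F_2|^2_g=8\rho_0$. As $\lambda\to0$, $\hat g_\lambda$ and the new $\d u_j$, $\hat\rho_j$ converge to the old ones, uniformly up to $\I$.
\end{thm}

The next proposition, proved in Appendix \ref{appB}, gives solutions to which Theorem \ref{main} applies. We call a Vlasov field \emph{localised} if it is smooth and, at $t=0$, is supported in $|z|\le1$ and in a compact set of non-zero momenta.

\begin{prop}\label{examples}
\begin{enumerate}
\item Let $v=t-|z|$ and let $m(v)$ be smooth, non-increasing, constant for $v\le-2$ and zero for $v\ge-1$. The Vaidya metric $\eta+2m(v)|z|^{-1}\d v^2$ satisfies the assumptions of Theorem \ref{main}.
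\item Let $g$ be admissible, with $\hat g$ close enough to $\hat\eta$ in $C^3$ on the compact set $\Wb\cap\{|u|\le6\}$. The stress-energy tensor of any localised massless Vlasov field on $g$ is that of a family of dusts.
\item Take any localised massless Vlasov field on $\eta$, and let $(u_a,\rho_a,\mu)$ be its dusts. For small $\e>0$ there is a solution satisfying the assumptions of Theorem \ref{main} whose dusts take the values $(u_a,\e\hat\rho_a)$ on $\I$. Its metric tends to $\eta$ in the norm $[\,\cdot\,]$ as $\e\to0$.
\end{enumerate}
\end{prop}

\section{Construction of the ansatz}

In Sections \ref{s41} and \ref{s42} we are in the setting of Theorem \ref{step}. We write $\hat\rho_j=\hat\alpha_j^2$, where $\hat\alpha_j$ is smooth and solves $(2\hat L_j+\hat\Box u_j)\hat\alpha_j=0$, and we set $K_0=\supp\hat\rho_0$.

A \emph{profile} is a tensor $P(p,\theta)$ which is $2\pi$-periodic in $\theta$, and independent of $\theta$ for $p\notin K_0$. We write $P'=\dr_\theta P$, and $\langle P\rangle$ for its mean. Given a phase $\Phi$, differential expressions in profiles are computed with
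\[
\D=D+\lambda^{-1}\d\Phi\otimes\dr_\theta,
\]
which corresponds to the substitution $\theta=\Phi/\lambda$.

\subsection{High-frequency expansion of the Ricci tensor}\label{s41}

Let $\Phi$ solve the eikonal equation for $g$, with rays transverse to $\I$, and let $\xi=\d\Phi$. The \emph{screen} $S=\ker\xi\cap\ker\d x$ is a spacelike plane field, smooth up to $\I$. For a symmetric tensor $k$, let $\pi k$ be the trace-free part of $k|_S$, extended by zero on $S^\perp$. We say that $k$ is \emph{TT} if $k=\pi k$. We also set
\[
\Ll=\nabla_{\nabla\Phi}+\half\Box_g\Phi .
\]
The first lemma is the computation of \cite{CB}.

\begin{lem}\label{CBlem}
Let $g^{(1)},g^{(2)}$ be profiles, with $g^{(1)}$ TT. Then $\Ric(g+\lambda g^{(1)}+\lambda^2g^{(2)})$ equals, up to $O(\lambda)$,
\[
\Ric(g)-\Ll g^{(1)\prime}-\tfrac14|g^{(1)\prime}|_g^2\,\xi\otimes\xi+\xi\odot\Big(\dive g^{(1)\prime}+\half(g^{(1)}\cdot g^{(1)\prime})'\xi+\bar g^{(2)\prime\prime}(\nabla\Phi,\cdot)\Big),
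\]
where $\Ll$ and $\dive$ act at fixed $\theta$.
\end{lem}

\begin{proof}
The linearised Ricci tensor is $\nabla^\nu\nabla_{(\alpha}k_{\beta)\nu}-\half\Box k_{\alpha\beta}-\half\nabla_\alpha\nabla_\beta\tr k$. Since $\xi$ is null, $g^{(1)}(\nabla\Phi,\cdot)=0$ and $\tr g^{(1)}=0$, it has no term of order $\lambda^{-1}$, and at order one it gives the linear terms above. In the quadratic terms of order one, both derivatives fall on $\theta$. These terms are therefore those of a plane wave, namely $(\half g^{(1)}\cdot g^{(1)\prime\prime}+\frac14|g^{(1)\prime}|^2_g)\xi\otimes\xi$.
\end{proof}

\begin{lem}\label{TT}
Let $\Phi=u_0$. All tensors in this statement are supported in $K_0$.
\begin{enumerate}
\item If $k=r\hat k$ is TT, then $\pi\Ll k=r^{-1}\pi\hat\Ll\hat k$. If moreover $\hat k$ is smooth on $\Wb$, then $[k]<\infty$ and $k\in\Lambda\Sc^1$, with a trace-free and purely angular leading part.
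\item If $E\in\Sc^{3/2}$, the equation $\pi\Ll k=\pi E$ has a TT solution in $\Lambda\Sc^2$.
\item If $E\in\Sc^{3/2}$ and $\bar E(\nabla\Phi,\cdot)=0$, then $E=\pi E+\xi\odot X$ with $X\in\Sc^{3/2}$.
\item If $X\in\Sc^{3/2}$, the equation $\bar b(\nabla\Phi,\cdot)=X$ has a solution $b\in\Lambda\Sc^{3/2}$.
\end{enumerate}
The solutions depend linearly and continuously on the data.
\end{lem}

\begin{proof}
Parallel transport of the screen along the rays is conformally covariant, and for a scalar we have $\Ll(r^{-1}\phi)=r^{-3}\hat\Ll\phi$. This gives the formula in 1. Let $\hat e_A$ be a $\hat g$-orthonormal frame of $S$. The forms $\hat e^A=\hat g(\hat e_A,\cdot)$ annihilate $\hat\nabla x$, which is parallel to $\dr_\sigma$ on $\I$. So they are smooth combinations of $\d y$, $\d x$ and $x\,\d\sigma$, and the rest of 1 follows.

Since $|\hat e_A|\lesssim x^{-1/2}$ and only integer powers of $x$ occur, $E(\hat e_A,\hat e_B)=O(x)$. Hence $r\pi E$ is smooth on $\Wb$, and we obtain 2 by solving $\pi\hat\Ll\hat k=r\pi E$ with $\hat k|_\I=0$.

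In 3 we have $E(\nabla\Phi,\cdot)=\half(\tr E)\xi$. Computing $\tr E$ in a null frame gives $\tr_SE=0$. Thus $E-\pi E$ vanishes on $\ker\xi\times\ker\xi$, and has the form $\xi\odot X$. For 4, take $\bar b=2\nu\odot X-X(\nabla\Phi)\,\nu\otimes\nu$ with $\nu=\d\tau/\d\tau(\nabla\Phi)$. These operations respect the weights, because $\gamma^{-1}(\xi,\d\tau)$ is smooth and non-zero up to $\I$.
\end{proof}

\subsection{The high-frequency hierarchy}\label{s42}

The non-oscillating errors will be removed with the next proposition, which is proved in Section \ref{conclusion} independently of the present section.

\begin{prop}\label{linear}
Consider an admissible solution, and a symmetric $E\in\Sc_0^{3/2}$ with $\dive_g\bar E=0$. There is $m\in\Lambda\Sc^{3/2}_0$ such that
\[
\mathcal Pm:=\frac{\d}{\d\e}\Big|_{\e=0}\big(\Ric(g+\e m)-T[g+\e m]\big)=E .
\]
\end{prop}

\begin{prop}\label{ansatz}
There are a phase $\Phi$ and profiles $G$, $U_j$, $r^2R_j=\hat A_j^2$ for $1\le j\le J$, all depending on $\lambda$, with the following properties. First,
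\begin{equation}\label{bounds}
\begin{gathered}
G=\gamma+\lambda\Lambda^{-1}W+O(\lambda)\quad\text{and}\quad G'=\lambda\Lambda^{-1}W'+O(\lambda^2)\quad\text{in }\Sc_0^{3/2},\\
\Phi-u_0,\ U_j-u_j,\ \hat A_j-\hat\alpha_j=O(\lambda)\quad\text{and}\quad U_j'=O(\lambda^2)\quad\text{in }C^\infty\text{ up to }\I,
\end{gathered}
\end{equation}
where $W$ is TT and as in Theorem \ref{step}, and $\hat A_j$ is supported in $\supp\hat\rho_j$. Second, $(xG,U_j,\hat A_j^2)$ solves \eqref{matter} up to $O(\lambda^\infty)$, and
\[
\Ric(\Lambda G)-\sum_{j\ge1}R_j\,\D U_j\otimes\D U_j=O(\lambda^\infty)\quad\text{in }\Sc_0^{3/2}.
\]
All bounds hold with any number of $\theta$-derivatives.
\end{prop}

\begin{proof}
We work with formal series in two parameters $(\lambda,\e)$, and eventually set $\e=\lambda$.

\emph{Step 1: the metric.} The unknowns are tensors $m_k\in\Lambda\Sc_0^{3/2}$, and profiles $w_k\in\Lambda\Sc^2$ and $b_k\in\Lambda\Sc^{3/2}$ of mean zero and supported in $K_0$, with $w_k$ TT. Let
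\[
g^\flat=g+\sum_{k\ge1}\e^km_k,
\]
let $(u_j^\flat,\hat\alpha_j^\flat)$ be the formal dusts on $g^\flat$ with unchanged values on $\I$, and let $\Phi=u_0^\flat$. Objects defined from $(g^\flat,\Phi)$ carry the sign $\flat$.

Choose $\chi_1^2+\chi_2^2=1$ on $\mathbb S^2$, each $\chi_l$ being supported in a disc. Over that disc the screen of $\I$ carries a $\hat g$-unit TT tensor $\mathbf e_l$. Let $W^\flat=r\hat W$ be the TT solution of $\pi^\flat\Ll^\flat W^\flat=0$ with
\[
\hat W|_\I=\sqrt8\,\hat\alpha_0\sum_{l=1,2}l^{-1}\chi_l\,\mathbf e_l\cos l\theta,
\]
and let $W=W^\flat|_{\e=0}$. We have $\frac14\langle|W^{\flat\prime}|^2_{g^\flat}\rangle=\rho_0^\flat$, since after multiplication by $r^2$ both sides solve the same transport equation and agree on $\I$. Our ansatz is
\[
\g=g^\flat+\lambda\Big(W^\flat+\sum_{k\ge1}\e^k\pi^\flat w_k\Big)+\lambda^2\sum_{k\ge0}\e^kb_k .
\]
As $\hat W|_\I$ does not depend on $\e$, the form of the $\hat e^A$ in Lemma \ref{TT} shows that the coefficients of $\g-g-\lambda W$ lie in $\Lambda\Sc_0^{3/2}$.

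\emph{Step 2: the other dusts.} For $j\ge1$, the function $c_j=(\hat g^\flat)^{-1}(\d\Phi,\d u_j^\flat)$ is invertible on $K_0\cap\Oc_j$, including on $\I$, by condition 3 of Definition \ref{dust}. We look for $U_j=u_j^\flat+\sum_{l\ge1}\lambda^lU^{(l)}$, with $U^{(1)\prime}=0$, and $\hat A_j=\hat\alpha^\flat_j+\sum_{l\ge1}\lambda^lA^{(l)}$. At order $\lambda^l$ with $l\geq1$, the eikonal and amplitude equations on $r^{-2}\g$ read
\[
2c_jU^{(l+1)\prime}+2\hat L_j^\flat U^{(l)}=\cdots,\qquad 2c_jA^{(l+1)\prime}+(2\hat L_j^\flat+\hat\Box^\flat u^\flat_j)A^{(l)}=\cdots .
\]
The first right-hand side involves only $U^{(l)\prime}$ and lower terms. The second involves only $U_j$, $A^{(l)\prime}$ and lower terms. At order $\lambda^0$ the equations hold with $A^{(1)\prime}=0$, because the term of order $\lambda$ in $\g$ is TT. The mean of each equation determines the mean of the $l$-th term, which we take to vanish on $\I$. The oscillating part then determines that of the $(l+1)$-th term. All coefficients are smooth up to $\I$ and have the required supports.

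\emph{Step 3: the error.} Let $E(\lambda,\e)=\Ric(\g)-\sum_{j\ge1}R_j\D U_j\otimes\D U_j$. By Lemma \ref{CBlem} it contains no negative power of $\lambda$. Its coefficients lie in $\Sc_0^{3/2}$. Indeed the matter terms have weight $2$, and the only term of weight $1$ in $\Lambda^{-1}(\g-g)$ is trace-free and angular, so it contributes nothing at weight $1$ (Remark \ref{news}).

Write $E(\lambda,\lambda)=\sum\lambda^kE_k$. The unknowns of index $k$ do not affect $E_l$ for $l<k$, and they affect $E_k$ only through the coefficient of $\e^k$ in $E(0,\e)$. When the $w_l$ vanish, Lemma \ref{CBlem} gives
\begin{equation}\label{E0}
E(0,\e)=\Ric(g^\flat)-T[g^\flat]+\d\Phi\odot X(\e),\qquad\langle X(\e)\rangle=0 .
\end{equation}
By Lemma \ref{TT} we can choose $b_0$ so that $X(0)=0$. Then $E_0=0$.

\emph{Step 4: induction.} Let $k\ge1$ and assume $E_l=0$ for $l<k$. The matter is conserved, so $E$ satisfies the contracted Bianchi identity of $\g$. At order $\lambda^{k-1}$ this identity is $\bar E_k'(\nabla u_0,\cdot)=0$. Hence $E_k-\langle E_k\rangle$ is the sum of a TT tensor and of a term $\d u_0\odot X$. We cancel the first with $w_k$, by Lemma \ref{TT}. This creates terms of the second form and changes the mean. We then cancel all the remaining oscillating terms with $b_k$.

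Now $E_k$ does not depend on $\theta$. At order $\lambda^k$, the Bianchi identity says that $\dive_g\bar E_k$ is a $\theta$-derivative, so $\dive_g\bar E_k=0$. By Proposition \ref{linear} we can choose $m_k$ with $\mathcal Pm_k=-E_k$. In view of \eqref{E0} and of $X(0)=0$, the new $E_k$ has the form $\d u_0\odot X$ with $\langle X\rangle=0$. A second modification of $b_k$ gives $E_k=0$.

Finally we set $\e=\lambda$ and sum the series $\Phi$, $G=\Lambda^{-1}\g$, $U_j$ and $\hat A_j$ by Borel's lemma.
\end{proof}

\subsection{From approximate to exact solutions}

Given a sequence $\lambda=\lambda_n\in(0,1]$, we call a sequence \emph{negligible} if each of its seminorms is $o(\lambda_n^N)$ for every $N$. When $\lambda_n=1$ this means that it tends to zero.

\begin{mydef}
An \emph{approximate solution} is a sequence $(G,U_a,R_a,\mu)$, indexed by $n$, of one of two types.
\begin{itemize}
\item[(I)] We have $\lambda=1$, $G=\gamma$ and $U_a=u_a$ for a fixed admissible metric with a family of dusts. The functions $r^2R_a\ge0$ solve the conservation law in \eqref{matter}, are bounded in $C^\infty$, depend continuously on $a$ and are supported in a fixed compact subset of $\Oc$. The measures $\mu$ have bounded mass, and $\Ric(g)-\int R_a\d u_a\otimes\d u_a\,\d\mu\to0$ in $\Sc^{3/2}_0$. The metric $g$ is vacuum on $\V$.
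\item[(II)] We have $\lambda\to0$, the profiles are those of Proposition \ref{ansatz}, and $\mu$ is the counting measure on $\{1,\dots,J\}$.
\end{itemize}
Its \emph{errors} are its defects in \eqref{matter} and \eqref{EV}. They are negligible.
\end{mydef}

For a profile $P$ and a function $f$ we write $P^f(p)=P\big(p,\lambda^{-1}(\Phi+f)(p)\big)$. In type (I) there is no $\theta$, and $P^f=P$.

\begin{thm}\label{exact}
Given an approximate solution, for $n$ large there is an admissible solution with measure $\mu$, whose metric equals $g$ on $\V$ and equals $\Lambda(G^0+k_n+h_n)$ on $\W$. Here $k_n$ is negligible in $\Sc_0^{3/2}$, $h_n\in\Sc_0^\infty$, and $\sup x^{-2}|u|^\kappa(|h_n|+|Dh_n|)$ is negligible. The dusts $(\tilde u_a,\tilde\rho_a)$ take the same values on $\I$ as $(U_a^0,R_a^0)$, and $\d\tilde u_a-\d(U_a^0)$ and $r^2(\tilde\rho_a-R^0_a)$ are negligible in $C^0$ up to $\I$, uniformly in $a$.
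\end{thm}

This theorem is proved in Section \ref{s5}. We first deduce the main results from it. Theorem \ref{step} follows from type (II), together with \eqref{bounds} and \eqref{cart}.

\begin{proof}[Proof of Theorem \ref{main}]
Partition $A$ into finitely many Borel sets of diameter at most $1/n$, and let $\mu_n$ put the mass of each set at one of its points. If $\mu$ has finite support, take $\mu_n=\mu$. Let $\chi_a$ be smooth functions on $\I$, continuous in $a$, compactly supported in $\Oc$ and equal to $1$ on $\supp\hat\rho_a$. Define $R_a$ by the conservation law and by $r^2R_a=\chi_a^2(\hat\rho_a+1/n)$ on $\I$. This is an approximate solution of type (I).

Theorem \ref{exact} gives a solution $g_{n,0}$ with finitely many dusts and $[g_{n,0}-g]\to0$. Absorb the masses $\mu_{n,j}$ of the atoms into the densities, which are squares on $\I$. We apply Theorem \ref{step} once for each dust, and obtain metrics $g_{n,1},g_{n,2},\dots$. The last one is vacuum, and we call it $g_n$. We choose each wavelength after the previous ones, and so small that all the quantities which vanish with the wavelengths add up to at most $1/n$. This gives \eqref{C0}. By Lemma \ref{complete}, $g_n$ is complete.

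It remains to prove \eqref{Lp}. Fix $n$, let $X_j$ be a given Cartesian component of $r\dr(g_{n,j}-g)$, and let $\W_*=\Wb\cap\{|u|\le u_*\}$ contain all the dusts. By \eqref{shape},
\[
X_{j+1}=X_j+B_j(\cdot,\Phi_\lambda/\lambda)+O(\lambda|u|^{-\kappa}),
\]
where $B_j$ is a component of $r\,\dr u_j\otimes W'$ for the dust being removed. Both $X_j$ and $B_j$ are continuous on $\W_*$, and $\langle B_j\rangle=0$. The intermediate metrics and screens are uniformly close to the original ones, so $|B_j|^2\le C\mu_{n,j}$ with $C$ independent of $n$ and $j$. This settles the case $p=\infty$ when $\mu$ has finite support.

In general, equip $\W_*\cap\{t=\mathrm{const}\}$ with the measure $\d\nu_t=r^{-2}\d z$. As $t\to\infty$ these slices and measures converge smoothly to $\W_*\cap\I$ and $\d u\,\d\omega$. The phase has no critical point on any slice with $t\in[0,\infty]$, since $\d t$ is timelike and the rays are transverse to $\I$. By non-stationary phase, as $\lambda\to0$ and uniformly in $t$,
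\[
\int\cosh X_{j+1}\,\d\nu_t\longrightarrow\int\langle\cosh(X_j+B_j)\rangle\,\d\nu_t\le e^{C\mu_{n,j}/2}\int\cosh X_j\,\d\nu_t .
\]
The inequality is Hoeffding's lemma. Since $\sum_j\mu_{n,j}=\mu(A)$, the final $X_j$ has $\int\cosh X_j\,\d\nu_t$ bounded uniformly in $n$ and $t$. Outside $\W_*$ it is $O(|u|^{-\kappa})$, and $2\kappa>1$. This proves \eqref{Lp}.
\end{proof}

\section{Global existence for the reduced system}\label{s5}

In this section we prove Theorem \ref{exact} and Proposition \ref{linear}.

\subsection{The reduced system}

We first localise the dusts. Choose functions $\ell_a$ on $\I$, with values in $[0,1]$ and compact support in $\Oc_a$, equal to $1$ near the supports of the $R_a$, and without critical points in $\{0<\ell_a<1\}$. By compactness of $A$, finitely many such functions suffice. We extend $\ell_a$ as a constant along the rays of $u_a$, and set
\[
d_a=\ell_a-\tfrac x{10},\qquad\Dc_a=\{d_a\ge\tfrac1{10}\}.
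\]
We let $\zeta_a$ be a fixed smooth non-decreasing function of $d_a$, equal to $0$ for $d_a\le\frac15$ and to $1$ for $d_a\ge\half$.

By Proposition \ref{flatten}, after adding negligible terms independent of $\theta$, we may assume that the errors evaluated at $\theta=\Phi/\lambda$ are \emph{flat} and negligible in every $\Sc^w$. The term added to $G$ is the tensor $k_n$ of Theorem \ref{exact}.

For a Lorentzian metric $\tg$, set $\tBox=\tg^{\alpha\beta}D_\alpha D_\beta$ and $Z_\nu(\tg)=\tg^{\alpha\beta}(D_\alpha\tg_{\beta\nu}-\half D_\nu\tg_{\alpha\beta})$. Since $\d\log\Lambda$ is bounded with all its derivatives,
\begin{equation}\label{ricci}
\Ric(\Lambda\tg)=-\half\tBox\tg+\sym DZ(\tg)+Q(\tg,D\tg),
\end{equation}
where $Q$ is smooth, uniformly on $\W$. The same formula holds for $\Ric(\tg)$ with another $Q$. Our gauge source is the profile $H=Z(G)$. Because $W$ is TT we have $H=Z(\gamma)+O(\lambda)$, and so $H'=O(\lambda)$.

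We look for a solution of the form
\[
\tg=G^f+h,\qquad\tilde u_a=U_a^f+\ffi_a,\qquad\tilde\rho_a=R_a^f+\beta_a,
\]
where $\ffi_a$ and $\beta_a$ are defined on $\Dc_a$. We set $\tilde L_a=\tg^{-1}\d\tilde u_a$, $L_0=\gamma^{-1}\d u_0$ and $\tilde T=\int\tilde\rho_a\d\tilde u_a\otimes\d\tilde u_a\,\d\mu$. We also allow a source $\mathcal R$, negligible in $\Sc_0^\infty$. The \emph{reduced system} is
\begin{gather}
\tBox h=\F:=-\tBox(G^f)+2\sym D(H^f)+2Q(\tg,D\tg)-2\tilde T-2\mathcal R,\label{W}\tag{\textbf W}\\
(x\tg,\tilde u_a,r^2\tilde\rho_a)\text{ solves \eqref{matter}},\qquad\ffi_a=r^2\beta_a=0\text{ on }\I,\label{T}\tag{\textbf T}\\
2L_0f=\ell_0\,(\Pi_\lambda h)(L_0,L_0),\qquad f=0\text{ on }\I.\label{P}\tag{\textbf P}
\end{gather}
The function $f$ is supported in $\supp\ell_0$. In type (I) we replace \eqref{P} by $f=0$. By \eqref{ricci}, a solution satisfies
\begin{equation}\label{gauge}
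\Ric(\Lambda\tg)-\tilde T=\sym D\Upsilon+\mathcal R,\qquad\Upsilon=Z(\tg)-H^f .
\end{equation}

Let $\mathcal E$ be the list formed by $\mathcal R$, the errors at $\theta=\Phi/\lambda$, and their derivatives up to order two. We will estimate
\[
V=\big(h,\ Dh,\ \lambda^{-1}(h-\Pi_\lambda h),\ f,\ Df,\ \lambda D^2f,\ \Box_\gamma f,\ \d\ffi_a,\ \beta_a,\ \mathcal E\big).
\]
Norms of quantities labelled by $a$ include a supremum over $a$.

\begin{prop}\label{reduced}
For $n$ large the reduced system has a smooth solution, with $h\in\Sc_0^\infty$ and $f,\ffi_a,\beta_a$ flat. For some fixed $M$ and $\tau_1=0$ it satisfies $\|V\|_{12}\lesssim\|\mathcal E\|_{12}$, uniformly in $n$. In type (I) we also have $\|V\|_N\lesssim\|\mathcal E\|_N$ uniformly in $n$, for every $N\ge12$ and $M\ge M(N)$.
\end{prop}

\subsection{Bootstrap assumption and first consequences}\label{boot}

To construct solutions we regularise \eqref{W}. Let $\chi$ be a cut-off equal to $1$ near $0$ and vanishing on $[1,\infty)$. For small $\delta>0$ we replace \eqref{W} by
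\begin{equation}\label{Wd}
\tBox h=\chi(\delta\tau)\,\Pi_\delta\F,\qquad h=f=0\quad\text{for }\tau\ge1/\delta .
\end{equation}
Near $\I$ the metric is then $G^0$. We solve \eqref{T} there by characteristics, and $\ffi_a,\beta_a$ are flat because the errors are. We then go towards the past in steps of length $c\min(\delta,\lambda)$. On each step the right-hand sides of \eqref{P} and \eqref{Wd} are already known. So we solve in turn a linear transport equation for $f$, a quasi-linear wave equation for $h$, and \eqref{T} on a given smooth metric. By finite speed of propagation, $h$ vanishes on $\V$.

We assume that the solution exists for $\tau\ge\tau_1$ and satisfies
\begin{equation}\label{BA}
\|V\|_{12}\le\e_0\lambda^{14},
\end{equation}
where $\e_0$ is a small constant. This holds for $\tau_1$ large. Until further notice, constants are independent of $n$, $\delta$, $\tau_1$ and $M$.

The slices of $\Dc_a$ are uniformly regular domains in $\Wb$, so the Sobolev inequality on them costs at most a factor $x^{-1}$. Hence
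\begin{equation}\label{Linf}
|D^kV|\lesssim\lambda^{-12}x^2|u|^{-\kappa}\|V\|_{12}\lesssim\e_0\lambda^2x^2\qquad\text{for }k\le10 .
\end{equation}
Together with \eqref{bounds}, this shows that $D\tg$ and $D^2\tilde u_a$ are bounded. It also shows that $x^{-1}\tilde L_a$ is uniformly close to $\hat L_a$ on $\Wb$, for $n$ large and $\e_0$ small. Thus $|\tilde L_a\ell_a|\le\frac1{100}|\tilde L_ax|$. It follows that $d_a$ increases with $\tau$ along the new rays, and that $\tilde\rho_a$ is supported in $\{\zeta_a=1\}$. So no boundary condition is needed on $\Dc_a$, and Lemma \ref{energy} applies there with $\zeta=1$ or $\zeta=\zeta_a$. These bounds also give the usual continuation criteria for the wave and eikonal equations. It therefore suffices to improve \eqref{BA}.

We call \emph{coefficient} any smooth function of $(p,\theta,V/\lambda)$, bounded with all its derivatives uniformly in $n$, evaluated at $\theta=(\Phi+f)/\lambda$. We write $O(v)$ for a linear combination of the components of $v$ with such coefficients. Then
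\begin{equation}\label{prod}
\|O(V)\|_{12}\lesssim\|V\|_{12}.
\end{equation}
Indeed, $\lambda D$ applied to $\theta$ gives $\d\Phi+\d f$. Moreover, in the Leibniz formula at most one factor $V$ carries more than six derivatives. The others are bounded by \eqref{Linf}, which compensates the factors $\lambda^{-1}$.

\subsection{Structure of the equations}

Let $\Theta_a=G^{\alpha\beta}\D_\alpha\D_\beta U_a$. Since $G^{-1}(\d\Phi,\d\Phi)=O(\lambda)$, \eqref{bounds} gives $\Theta_a'=O(\lambda)$. With $S_a=\ker\d\tilde u_a\cap\ker\d\tau$, we introduce
\[
\psi_a=\tBox\tilde u_a-\Theta_a^f,\qquad\Y_a=D^2\ffi_a|_{S_a}.
\]

\begin{lem}\label{structure}
We have $\F=O(V)$, where the terms labelled by $a$ are integrated against $\mu$. On $\Dc_a$ we have
\begin{gather}
D_{\tilde L_a}\d\ffi_a=O(V),\qquad\tilde L_a\beta_a=-\tilde\rho_a\psi_a+O(V),\label{dust1}\\
\tilde L_a\psi_a=O\big(V,\ \tBox h,\ \Y_a,\ \Y_a\otimes\Y_a\big),\qquad\tr_{S_a}\Y_a=\psi_a+O(V).\label{dust2}
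\end{gather}
\end{lem}

\begin{proof}
For any profile $P$,
\begin{align*}
D(P^f)&=(\D P)^f+\lambda^{-1}\d f\otimes P'^f,\\
D^2(P^f)&=(\D^2P)^f+2\lambda^{-1}\d f\odot(\D P')^f+\lambda^{-1}D^2f\otimes P'^f+\lambda^{-2}\d f\otimes\d f\otimes P''^f .
\end{align*}
For $P\in\{G,H,\Theta_a,R_a,U_a\}$ we have $P'=O(\lambda)$. So $(\D P)^f$ is a coefficient and $D(P^f)=(\D P)^f+O(V)$. Since $U_a'=O(\lambda^2)$, $(\D^2U_a)^f$ is also a coefficient, and
\begin{equation}\label{hess}
D^2\tilde u_a=(\D^2U_a)^f+D^2\ffi_a+O(Df,\lambda D^2f).
\end{equation}
If $P$ is an error, or one of its first two $\D$-derivatives, then $P$ is negligible, so $P^f=P^0+O(f)=O(V)$.

The large terms come from the second derivatives of $G$. Both $\tg^{-1}-\gamma^{-1}$ and $\d\Phi-\d u_0$ are $\lambda$ times a coefficient. Therefore
\begin{align*}
\tBox(G^f)-(G^{\alpha\beta}\D_\alpha\D_\beta G)^f&=\frac{2L_0f-h(L_0,L_0)}\lambda\,(\lambda^{-1}G'')^f+O(h,Df,\lambda D^2f,\Box_\gamma f).
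\end{align*}
On the support of $G''$ we have $\ell_0=1$, and by \eqref{P} the fraction equals $\lambda^{-1}(\Pi_\lambda h-h)(L_0,L_0)$. So the right-hand side is $O(V)$. Comparing $\F$ with the identity \eqref{ricci} for the profile $G$, we obtain $\F=O(V)$.

We turn to the dusts and drop the label $a$. Let $\tilde\nabla$ be the connection of $\tg$. The equations \eqref{T} imply
\begin{gather*}
2\tilde L^\alpha D_\alpha D_\nu\tilde u=-(D_\nu\tg^{-1})(\d\tilde u,\d\tilde u),\\
\tilde L\tilde\rho=-\tilde\rho\big(\tBox\tilde u-Z(\tg)(\tilde L)+\tilde L\log\Lambda\big),\\
\tilde L(\tBox\tilde u)=-\big|\tilde\nabla^2\tilde u|_S\big|_{\tg}^2+\half(\tBox\tg)(\tilde L,\tilde L)+Q_1(\tg,D\tg,\d\tilde u),\\
\tr_S\tilde\nabla^2\tilde u=\tBox\tilde u-Z(\tg)(\tilde L),
\end{gather*}
with $Q_1$ smooth. The last two use $\tilde\nabla^2\tilde u(\tilde L,\cdot)=0$. The third is the Raychaudhuri equation $\tilde L\Box_{\tg}\tilde u=-|\tilde\nabla^2\tilde u|^2_{\tg}-\Ric(\tg)(\tilde L,\tilde L)$, in which we inserted \eqref{ricci}; the term $\tilde L(Z(\tg)(\tilde L))$ cancels between the two sides. The profiles satisfy the same four identities, up to the errors and their first two derivatives. We evaluate these at $\theta=(\Phi+f)/\lambda$ and subtract. By \eqref{hess} and the formula for $\tBox(G^f)$, this gives \eqref{dust1} and \eqref{dust2}.
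\end{proof}

\subsection{Energy estimates}

\begin{proof}[Proof of Proposition \ref{reduced}]
We write $\|\cdot\|$ for $\|\cdot\|_{12}$ and $\|\cdot\|_\zeta$ for $\|\cdot\|_{12,\zeta_a}$. We apply Lemmas \ref{energy} and \ref{elliptic} after commuting with $\lambda^kD^k$, $k\le12$. Up to harmless curvature terms of $e$, the commutators are sums of terms
\[
\lambda^{j-1}D^jq\cdot(\lambda D)^{k-j+1}v,\qquad1\le j\le k,
\]
where $q$ is $\tg^{-1}$, $\tilde L_a$ or the projection on $S_a$, and $v$ is $Dh$, $\d\ffi_a$, $\beta_a$ or $\psi_a$. In each case $q=P^f+O(V)$ with $P'=O(\lambda)$. Arguing as for \eqref{prod}, we bound the commutators by $\|V\|$, plus $\|\psi\|_\zeta$ when $v=\psi_a$. The low derivatives of $\psi_a$, $\Y_a$ and $\tBox h$ are controlled by \eqref{Linf}.

\emph{The metric.} By \eqref{Wd} and Lemmas \ref{moll} and \ref{structure} we have $\|\tBox h\|\lesssim\|V\|$. Thus
\begin{equation}\label{esth}
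\|h\|+\|Dh\|+\lambda^{-1}\|h-\Pi_\lambda h\|\lesssim M^{-1}\|V\| .
\end{equation}

\emph{The dusts.} Lemma \ref{elliptic} and \eqref{dust2} give $\|\Y\|_\zeta\lesssim\|\psi\|_\zeta+\|V\|$. The transport equation in \eqref{dust2} then gives $\|\psi\|_\zeta\lesssim M^{-1}(\|\psi\|_\zeta+\|V\|)$. So $\|\psi\|_\zeta\lesssim\|V\|$ for $M$ large. Since $\zeta_a=1$ on the support of $\tilde\rho_a$, \eqref{dust1} yields
\begin{equation}\label{estd}
\|\d\ffi\|+\|\beta\|\lesssim M^{-1}\|V\| .
\end{equation}

\emph{The phase.} Write \eqref{P} as $L_0f=v$. By Lemma \ref{moll}, $\|v\|+\|Dv\|+\lambda\|D^2v\|\lesssim\|V\|$. The field $L_0$ does not depend on $n$, so
\begin{equation}\label{estf}
\|f\|+\|Df\|+\lambda\|D^2f\|\lesssim M^{-1}\|V\| .
\end{equation}
Next, with $q=\gamma^{-1}-\tg^{-1}$,
\[
\gamma^{\alpha\beta}D_\alpha D_\beta h=\tBox h+D_\alpha(q^{\alpha\beta}D_\beta h)-(D_\alpha q^{\alpha\beta})D_\beta h .
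\]
Both $\lambda^{-1}q$ and $Dq$ are coefficients. Applying $\Pi_\lambda$ and Lemma \ref{moll}, we find $\|\Box_\gamma v\|\lesssim\|V\|$. With $\nabla$ the connection of $\gamma$, we have
\[
L_0\Box_\gamma f=\Box_\gamma v-2\nabla^\alpha\nabla^\beta u_0\,\nabla_\alpha\nabla_\beta f+O(Df).
\]
Let $S_0$ be the screen of $u_0$. The tensor $\nabla^\alpha\nabla^\beta u_0$ annihilates $\d u_0$, so it only involves the directions $L_0$ and $S_0$. The middle term is therefore $O(D^2f|_{S_0},Dv,Df)$. In a null frame we also find $\tr_{S_0}D^2f=\Box_\gamma f+O(Dv,Df)$. Lemmas \ref{energy} and \ref{elliptic} now give
\begin{equation}\label{estbox}
\|\Box_\gamma f\|\lesssim M^{-1}\|V\| .
\end{equation}

\emph{Closing the bootstrap.} Adding \eqref{esth}--\eqref{estbox} we get $\|V\|\le CM^{-1}\|V\|+C\|\mathcal E\|$. We fix $M$ large and obtain $\|V\|\lesssim\|\mathcal E\|$. As $\mathcal E$ is negligible, this improves \eqref{BA} for $n$ large, independently of $\delta$. The regularised solution thus exists down to $\tau=0$.

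\emph{Higher regularity.} Fix $n$ and argue by induction on $N>12$. In each product occurring at order $N$, all factors but one involve at most $N/2+2\le N-3$ derivatives of $V$. These are bounded pointwise by the estimate at order $N-1$. No smallness was used above, other than that of $M^{-1}$ and the consequences of \eqref{Linf}. The same proof therefore gives $\|V\|_N\le C_NM^{-1}\|V\|_N+C_N\|\mathcal E\|_N$ for $M$ large, with $C_N$ independent of $\delta$ and $M$. In type (I), $C_N$ is also independent of $n$. Hence $\|V\|_N\lesssim\|\mathcal E\|_N$ for all large $M$.

By the Arzel\`a--Ascoli theorem, $(h,f)$ converges in $C^\infty_{\mathrm{loc}}$ along a sequence $\delta\to0$, and the limit is flat. The dusts converge too, since they obey uniform bounds and their limit is determined by the metric and by the values on $\I$. The limit solves the reduced system.
\end{proof}

\subsection{Conclusion}\label{conclusion}

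\begin{proof}[Proof of Theorem \ref{exact}]
Take $\mathcal R=0$. The tensor $\tilde T$ is trace-free and conserved. So \eqref{gauge} and the Bianchi identity give $|\tBox\Upsilon|\le C_n(|\Upsilon|+|D\Upsilon|)$. Since $\Upsilon\in\Sc^\infty_0$, Lemma \ref{energy} with $M\gg C_n$ gives $\Upsilon=0$, and \eqref{EV} holds. The estimates follow from \eqref{Linf} and Proposition \ref{reduced}, with $h_n=h+G^f-G^0$.

We check admissibility. The form $\d\tau$ is still uniformly timelike. Hence a past-directed causal curve in $\W$ has finite $e$-length, and reaches $\Sigma_0$ if it is inextendible. A curve starting in $\V$ is $g$-causal until it enters $\W$, so $\Sigma_0$ is a Cauchy hypersurface. For the new set $\Oc$ we take the union of the rays issued from a small neighbourhood in $A\times\I$ of the support of the densities. If two phases have parallel differentials at a point, this holds along a whole ray, and hence on $\I$. There the differentials are unchanged in type (I), and changed by $O(\lambda)$ in type (II), where $A$ is finite. So condition 3 of Definition \ref{dust} persists.
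\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By Proposition \ref{flatten} we may assume that $E$ is flat. The given solution is an approximate solution of type (I) without errors. We apply Proposition \ref{reduced} with $\mathcal R=E/n$. The sequence $nV$ is bounded in all our norms, so a subsequence converges. The limits $\dot h$ of $nh$ and $\dot\Upsilon$ of $n\Upsilon$ lie in $\Sc_0^\infty$, and \eqref{gauge} gives $\mathcal P(\Lambda\dot h)=\sym D\dot\Upsilon+E$. Both $\mathcal P(\Lambda\dot h)$ and $E$ satisfy the Bianchi identity of $g$, so $\dot\Upsilon=0$ as above.
\end{proof}

\appendix

\section{Expansions at null infinity}\label{appA}

Let $g'$ be admissible and $k\in\Lambda\Sc^w$, with $w\ge1$. By \eqref{ricci}, $\Ric(g'+k)-\Ric(g')$ has weight $w$ near $\I$. The quadratic terms have weight $2w$, each angular derivative gains $\half$, and by \eqref{model} we have $g'=-2\,\d u\,\d r+r^2\d\omega^2+\Lambda O(x)$. The leading part is therefore given, for each $\omega$, by the linearised Ricci operator $\mathcal N$ of the flat metric
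\[
-2\,\d u\,\d r+r^2\delta_{AB}\d y^A\d y^B,
\]
acting on tensors independent of $y$. Let
\[
k=q\,\d u^2+2r^2b_A\,\d u\,\d y^A+r^2(2c\,\delta_{AB}+s_{AB})\d y^A\d y^B,\qquad\delta^{AB}s_{AB}=0 .
\]
A direct computation gives
\begin{equation}\label{N}
\begin{gathered}
(\mathcal Nk)_{rr}=-2r^{-1}\dr_r^2(rc),\qquad(\mathcal Nk)_{rA}=-\half r^{-2}\dr_r(r^4\dr_rb_A),\\
(\mathcal Nk)_{AB}=\big(2\dr_u\dr_r(r^2c)+\dr_r(rq)\big)\delta_{AB}+r\,\dr_u\dr_r(rs_{AB}),\\
(\mathcal Nk)_{uu}=-2\dr_u^2c-r^{-1}\dr_uq,\qquad(\mathcal Nk)_{uA}=\half r^2\dr_u\dr_rb_A .
\end{gathered}
\end{equation}
With $P=\delta^{AB}E_{AB}$, the Bianchi identity of the flat metric reads
\begin{equation}\label{Bianchi}
\begin{gathered}
\dr_r(r^2E_{uu})+\half\dr_uP=0,\qquad\dr_r(r^2E_{uA})+r^2\dr_uE_{rA}=0,\\
2rE_{ur}+r^2\dr_uE_{rr}+\half\dr_rP=0 .
\end{gathered}
\end{equation}
Leading parts of weight $w$ are homogeneous in $r$:
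\[
c,\ s,\ E_{uu}\propto r^{-w},\qquad b\propto r^{-w-\frac12},\qquad q\propto r^{1-w},\qquad E_{uA}\propto r^{\frac12-w}.
\]

\begin{remark}\label{news}
If $w=1$ and only $s$ is non-zero, then $\mathcal Nk=0$. This also holds for profiles. Indeed $\Phi$ is smooth on $\Wb$, so at leading order $\D$ only replaces $\dr_u$ by $\dr_u+\lambda^{-1}(\dr_u\Phi|_\I)\dr_\theta$.
\end{remark}

\begin{lem}\label{solveN}
Let $w\ge\frac32$. If $E$ is the leading part of a symmetric tensor in $\Sc_0^w$ and satisfies \eqref{Bianchi}, then $E=\mathcal Nk$, where $k$ is the leading part of a tensor in $\Lambda\Sc_0^w$ depending linearly and continuously on $E$.
\end{lem}

\begin{proof}
We subtract tensors $\mathcal Nk$ from $E$, which preserves \eqref{Bianchi}. All integrations in $u$ start from $u=-1$, where $E$ vanishes to infinite order.

As $w\ne0,1$, we cancel $E_{rr}$ with $c$, and the trace-free part of $E_{AB}$ with $s$. If $w\ne\frac52$ we cancel $E_{rA}$ with $b$. If $w=\frac52$, then \eqref{Bianchi} gives $\dr_uE_{rA}=0$, so $E_{rA}$ already vanishes. Likewise we cancel $P$ with $q$ if $w\ne2$, while $P$ already vanishes if $w=2$.

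Now \eqref{Bianchi} gives $E_{ur}=0$ and $(w-2)E_{uu}=(w-\frac52)E_{uA}=0$. If $w=2$ we cancel $E_{uu}$ with $q$, and if $w=\frac52$ we cancel $E_{uA}$ with $b$. By \eqref{N} and \eqref{Bianchi} this does not affect the other components.

The integrands which define $s$, and then $q$ and $b$ in the last step, are symbols in $u$ of orders $w-1-\kappa$, $-\kappa$ and $1-\kappa$. These orders exceed $-1$, so integration raises each of them by one. This gives $k\in\Lambda\Sc_0^w$.
\end{proof}

\begin{prop}\label{flatten}
\begin{enumerate}
\item Given an approximate solution, one can add to $G$ a negligible element of $\Sc_0^{3/2}$, and to $U_a$ and $r^2R_a$ negligible smooth functions vanishing on $\I$, so that the errors at $\theta=\Phi/\lambda$ become flat and negligible in every $\Sc^w$. The added terms do not depend on $\theta$, and $R_a$ remains supported in $\{\ell_a=1\}$.
\item In the setting of Proposition \ref{linear}, there is $m\in\Lambda\Sc^{3/2}_0$ such that $\mathcal Pm-E$ is flat.
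\end{enumerate}
\end{prop}

\begin{proof}
We work with Taylor series in $x$. Given $g'$ and the values of $U_a^0$ and $r^2R_a^0$ on $\I$, the equations \eqref{matter} determine the series of the dusts, and hence that of $T[g']$. The recursion uses only derivatives, products, and divisions by $\det\hat g'$ and $\hat L_ax$ on $\I$, which stay away from zero. Since all derivatives of $G^0,U^0_a,r^2R_a^0$ are polynomially bounded in $\lambda^{-1}$, negligible changes in the recursion produce negligible changes in each coefficient.

Moreover, changing $g'$ by an element of $\Lambda\Sc^w$, $w\ge\frac32$, changes $\hat g'$ by $O(x^{w-1})$ on $\Wb$. It then changes $u_a$ by $O(x^w)$ and, by the divergence form of \eqref{matter}, $\hat\rho_a$ by $O(x^{w-1})$. So $T[g']$ changes only at weight $w+1$.

We start from $g'=\Lambda G^0$. The series $\Ric(g')-T[g']$ has weight $\frac32$ and negligible coefficients. It satisfies the Bianchi identity exactly, so its leading part satisfies \eqref{Bianchi}. Lemma \ref{solveN} gives a negligible correction of $g'$ which raises the weight by $\half$. Iterating, we obtain corrections $k^{(w)}$ of all weights $w\ge\frac32$. The series of the resulting dusts differ from those of $U_a^0$ and $r^2R_a^0$ by negligible coefficients.

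We sum the corrections as $\sum_w\chi(x/x_w)k^{(w)}$, and likewise for the dusts. For each $w$, the sequence $\lambda_n^{-w}k^{(w)}$ is bounded. We can therefore choose small $x_w$, independent of $n$, such that the sums converge and are negligible. The new errors are negligible and have vanishing Taylor series at $\theta=\Phi/\lambda$, so part 1 follows from Taylor's formula. Part 2 follows from the same iteration applied to $\mathcal Pm-E$, which satisfies the Bianchi identity of $g$.
\end{proof}

\section{Completeness and examples}\label{appB}

\begin{lem}\label{complete}
For an admissible metric, every future inextendible causal geodesic which stays in $\W$ is future complete. Consequently, if two admissible metrics agree on $\V$ and one of them is complete, so is the other.
\end{lem}

\begin{proof}
Let $c(s)$, $s\geq0$, be such a geodesic, affinely parametrised. We have $|\dot c|\approx\dot\tau$, so $\tau\to\infty$ along $c$. By \eqref{model}, $2\dot\sigma(\dot\sigma+\dot\tau)\le Cx\dot\tau^2$. Hence $\dot\sigma\le Ce^{-\tau}\dot\tau$, and $u$ stays bounded.

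For bounded $u$ and large $r$, the field $X=\dr_u+r\dr_r$ of the coordinates $(u,r,\omega)$ is bounded and uniformly timelike for $\gamma$, and $\mathcal L_Xg=g+r^2\d\omega^2+\Lambda O(x)$. The energy $\mathsf E=-g(X,\dot c)\approx r\dot\tau$ thus satisfies
\[
\dot{\mathsf E}=-\half\mathcal L_Xg(\dot c,\dot c)\le-\half g(\dot c,\dot c)+Ce^{-\tau}\dot\tau\,\mathsf E .
\]
Gronwall's lemma gives $\frac{\d}{\d s}e^\tau\approx\mathsf E\lesssim1+s$, so $s\to\infty$. For the last claim, a causal geodesic which enters $\V$ stays there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
\emph{Part 1.} We have $g\ge\eta$ as quadratic forms, so $g$-causal vectors are $\eta$-causal and $\eta$-timelike covectors are $g$-timelike. Also $\Lambda^{-1}(g-\eta)\in\Sc^1$. Since $\eta$ is admissible, so is $g$. It equals $\eta$ on $\V$, hence is complete by Lemma \ref{complete}. Finally $\Ric(g)=-2|z|^{-2}\frac{\d m}{\d v}\d v\otimes\d v$ is a single dust with phase $v$.

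\emph{Part 2.} Let $A=\{a\in\R^3:|a|=3\}$, with its area measure. For $\eta$, take $u_a=t-|z-a|$ on the rays issued from $\{t=0,\ |z|\le\frac32\}$. These rays stay in $\{\frac32\le|u|\le5\}$, do not cross for a fixed $a$, and reach $\I$ transversally. The function $u_a$ is smooth up to $\I$. Moreover, for each $|z|\le\frac32$, the direction of the ray issued from $z$ depends diffeomorphically on $a\in A$.

These properties are stable under $C^1$-small perturbations of the null geodesic flow on a compact set. They therefore hold for $\hat g$, if $u_a$ is the outgoing solution of the eikonal equation with the same values at $t=0$. A ray determines its label $a$, which gives condition 3 of Definition \ref{dust}.

Each particle has a momentum $-\varsigma\,\d u_a$ for a unique pair $(a,\varsigma)\in A\times(0,\infty)$, and this pair is constant along its trajectory. We use $(a,\varsigma)$ as variables in the integral defining the stress-energy tensor, and integrate in $\varsigma$. This gives the form \eqref{EV} with smooth $\rho_a\ge0$. By Liouville's theorem, the current of the particles with given $(a,\varsigma)$ is conserved. Hence $\rho_a$ satisfies \eqref{matter}, which also shows that $\hat\rho_a$ is smooth up to $\I$.

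\emph{Part 3.} For any sequence $\e_n\to0$, the metric $\eta$ with $R_a=\e_n\rho_a$ is an approximate solution of type (I). We apply Theorem \ref{exact}, \eqref{cart} and Lemma \ref{complete}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} Y. Angelopoulos, Semi-global constructions of spacetimes containing curvature singularities, arXiv:2010.05876.
\bibitem{BFJST} L. Bigorgne, D. Fajman, J. Joudioux, J. Smulevici and M. Thaller, Asymptotic stability of Minkowski space-time with non-compactly supported massless Vlasov matter, \emph{Arch. Ration. Mech. Anal.} 242 (2021).
\bibitem{BBM} H. Bondi, M. van der Burg and A. Metzner, Gravitational waves in general relativity VII, \emph{Proc. Roy. Soc. A} 269 (1962).
\bibitem{Bu} G. A. Burnett, The high-frequency limit in general relativity, \emph{J. Math. Phys.} 30 (1989).
\bibitem{CB} Y. Choquet-Bruhat, Construction de solutions radiatives approch\'ees des \'equations d'Einstein, \emph{Comm. Math. Phys.} 12 (1969).
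\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.
\bibitem{DHR} M. Dafermos, G. Holzegel and I. Rodnianski, A scattering theory construction of dynamical vacuum black holes, \emph{J. Differential Geom.} 126 (2024).
\bibitem{Gr} E. Grenier, Semiclassical limit of the nonlinear Schr\"odinger equation in small time, \emph{Proc. Amer. Math. Soc.} 126 (1998).
\bibitem{HV} P. Hintz and A. Vasy, Microlocal analysis near null infinity in asymptotically flat spacetimes, arXiv:2302.14613.
\bibitem{HL18} C. Huneau and J. Luk, High-frequency backreaction for the Einstein equations under polarized $\mathbb U(1)$ symmetry, \emph{Duke Math. J.} 167 (2018).
\bibitem{HLs} C. Huneau and J. Luk, High-frequency solutions to the Einstein equations, arXiv:2404.07659.
\bibitem{HL25} C. Huneau and J. Luk, High-frequency backreaction for the Einstein equations under $\mathbb U(1)$ symmetry: from Einstein-dust to Einstein-Vlasov, arXiv:2506.21779.
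\bibitem{JTV} J. Joudioux, M. Thaller and J. A. Valiente Kroon, The conformal Einstein field equations with massless Vlasov matter, arXiv:1903.12251.
\bibitem{LR} H. Lindblad and I. Rodnianski, The global stability of Minkowski space-time in harmonic gauge, \emph{Ann. of Math.} 171 (2010).
\bibitem{LS} H. Lindblad and V. Schlue, Scattering from infinity for semilinear wave equations satisfying the null condition or the weak null condition, \emph{J. Hyperbolic Differ. Equ.} 20 (2023).
\bibitem{LuR} J. Luk and I. Rodnianski, High-frequency limits and null dust shell solutions in general relativity, arXiv:2009.08968.
\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).
\bibitem{Sa} R. K. Sachs, Gravitational waves in general relativity VIII, \emph{Proc. Roy. Soc. A} 270 (1962).
\bibitem{Ta} M. Taylor, The global nonlinear stability of Minkowski space for the massless Einstein--Vlasov system, \emph{Ann. PDE} 3 (2017).
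\bibitem{T21} A. Touati, Global existence of high-frequency solutions to a semi-linear wave equation with a null structure, arXiv:2109.15204.
\bibitem{T22} A. Touati, Geometric optics approximation for the Einstein vacuum equations, arXiv:2206.12318.
\bibitem{T24} A. Touati, The reverse Burnett conjecture for null dusts, arXiv:2402.17530.
\bibitem{Wa} R. M. Wald, \emph{General relativity}, University of Chicago Press, 1984.
\end{thebibliography}

\end{document}
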